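\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\Prob}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-uniqueness of self-similar profiles]{Self-similar profiles of Smoluchowski's coagulation equation --- \\ counterexamples to uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coagulation with a homogeneous kernel of degree $\gamma<1$ is expected to be governed by a self-similar profile which is determined by its mass. We show that uniqueness of the profile fails in every such degree. There are strictly positive real-analytic kernels with uncountably many rapidly decaying profiles of unit mass. For $0<\gamma<1$ they can be chosen comparable to the product kernel. Kernels comparable to $(x+y)^\gamma$, among them rational kernels which are bounded above and away from zero, can have arbitrarily many profiles. The proof constructs profiles along geometric ladders of scales whose steps can be prescribed independently.
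\end{abstract}
\maketitle

\section{Introduction}
Suppose that clusters of sizes $x$ and $y$ merge at rate $K(x,y)$. In the mean-field description, the density $f(t,x)$ of clusters of size $x$ solves Smoluchowski's equation
\begin{equation}\label{e:smol}
\partial_t\int_0^x yf(t,y)\,dy=-\int_0^x\int_{x-y}^\infty yK(y,y')f(t,y)f(t,y')\,dy'\,dy .
\end{equation}
Most kernels in applications are homogeneous. If the degree is $\gamma<1$, it is natural to look for solutions of unit mass of the form
\begin{equation}\label{e:ansatz}
f(t,x)=t^{-2/(1-\gamma)}\,\Phi\big(xt^{-1/(1-\gamma)}\big).
\end{equation}
The scaling hypothesis predicts a single universal shape $\Phi$ for large times, cf.\ \cite{dongen.ernst.88,leyvraz.03,canizo.throm.21}. Two questions precede any discussion of convergence: does a profile $\Phi$ exist, and is there only one?

Existence was established for large classes of kernels in \cite{fournier.laurencot.05,escobedo.al.05}. Uniqueness has been an open problem since then. It holds for the constant kernel \cite{menon.pego.04}, for small perturbations of it \cite{niethammer.al.16,canizo.throm.21,throm.21}, for the kernels $2(xy)^{-\alpha}$ with $\alpha>0$ \cite{laurencot.18}, and for the diagonal kernel \cite{laurencot.al.18}. We know of no kernel of degree $\gamma<1$ in the literature which has two profiles of the same finite mass.

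The main result of this paper is that such kernels exist for every $\gamma<1$. They can be taken of the form
\[
K(x,y)=(x+y)^\gamma\,Q^\alpha P(Q),\qquad Q:=\frac{xy}{(x+y)^2},
\]
where $P$ is a polynomial which is strictly positive on the interval $[0,1/4]$. For any $\alpha>0$ we obtain uncountably many profiles of unit mass. The choice $\alpha=\gamma/2$ gives a kernel comparable to the product kernel $(xy)^{\gamma/2}$. For $\alpha=0$, which includes kernels comparable to a constant, the number of profiles can be made as large as we please. All these profiles have finite moments of every order $k\geq1$. Thus they are unrelated to the families in \cite{menon.pego.04}, which are parametrised by fat tails.

The idea that geometric ladders can cause non-uniqueness appears in work of Kallsen and Kr\"uhner \cite[Section 3]{kallsen.kruehner.16}. They observe that a Markov process which jumps from $x$ to $2x$ at rate $1/x$ can leave the origin along any of the geometric ladders $k2^{\mathbb Z}$, although its symbol is analytic. They select a ladder by modifying the generator and recover the original generator by compactness. In a solution \eqref{e:ansatz}, a tagged unit of mass also performs a jump process which starts from the origin. The example does not carry over literally, because profiles have densities and the dilation $k$ is fixed by the mass. In our construction, each rung of the ladder is an approximate dilated copy of a whole profile, and the freedom of choice lies in the ratios of consecutive rungs.

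Several earlier works describe related phenomena.
\begin{itemize}
\item The closest one is \cite{mcleod.al.11}, where formal asymptotics for product kernels of small degree lead to a profile consisting of a train of peaks.
\item Oscillations and instabilities for kernels on or near the diagonal are studied in \cite{laurencot.al.18,herrmann.al.17}.
\item Non-uniqueness is known for two other problems, namely for the Cauchy problem with a non-homogeneous kernel \cite{norris.99} and for constant flux solutions, which have infinite mass \cite{ferreira.al.24}.
\end{itemize}
Some of our tools are borrowed as well. The tagged particle is taken from \cite{deaconu.al.02}, and profiles were obtained from fixed-point theorems in \cite{fournier.laurencot.05,escobedo.al.05}. Altering an equation and showing afterwards that the alteration is inactive is the penalisation method familiar from elliptic problems, cf.\ \cite{delpino.felmer.96}.

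Section \ref{s:profiles} rewrites the profile equation in terms of a generator and provides an existence theorem in which the kernel may depend on the solution. The counterexamples are stated in Section \ref{s:examples}. They follow from a theorem on profiles with a prescribed ladder, which is the subject of Section \ref{s:ladders}. The longer proofs are collected in Section \ref{s:proofs}, and the appendix verifies some elementary inequalities.

\subsection{Notation}
We fix $\gamma<1$ and put $\beta:=1-\gamma$. The letters $c,C$ stand for positive finite constants which may change from line to line. Unless stated otherwise they depend only on $\gamma$ and on their subscripts. $\Prob$ is the set of probability measures on $(0,\infty)$ with the topology of weak convergence. For a finite measure $\mu$ on $(0,\infty)$ we always write
\[
m(b):=\mu((0,b]),\qquad \nu(dz):=z^{-1}\mu(dz).
\]
We fix a smooth nonincreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The function $\chi_{[a,b]}(t):=\chi(a/t)\chi(t/b)$ equals $1$ on $[a,b]$ and vanishes outside $(a/2,2b)$. Maximum and minimum are denoted by $\vee$ and $\wedge$, and $\rho=\rho(z,w):=(z\vee w)/(z\wedge w)$ for $z,w>0$.

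\section{Profiles and the existence theorem}\label{s:profiles}
Inserting \eqref{e:ansatz} into \eqref{e:smol} leads to the following standard notion.

\begin{defn}
\begin{enumerate}
\item A \emph{kernel} is a continuous symmetric function $K:(0,\infty)^2\to[0,\infty)$ with $K(\lambda x,\lambda y)=\lambda^\gamma K(x,y)$ for all $\lambda>0$.
\item A \emph{profile} of $K$ is a measurable function $\Phi\geq0$ on $(0,\infty)$ such that $\int_0^\infty x\Phi(x)\,dx=1$ and
\begin{equation}\label{e:profile}
x^2\Phi(x)=\beta\int_0^x\int_{x-y}^\infty yK(y,y')\Phi(y)\Phi(y')\,dy'\,dy
\end{equation}
for almost every $x$. Profiles which agree almost everywhere are identified.
\end{enumerate}
\end{defn}

\begin{rem}\label{r:multiple}
Equation \eqref{e:profile} is invariant under $\Phi\mapsto\lambda^{1+\gamma}\Phi(\lambda\,\cdot)$. This symmetry changes the mass, so it is removed by the normalisation. Moreover, $\Phi\mapsto\lambda^{-2}\Phi(\cdot/\lambda)$ is a bijection from the profiles of $K$ to those of $\lambda^\beta K$.
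\end{rem}

We measure all kernels against the \emph{reference kernel}
\[
K_0(x,y):=\frac{2x^\gamma y^\gamma}{x^\gamma+y^\gamma-(x+y)^\gamma},
\]
which equals $2$ for $\gamma=0$. It is chosen such that the moment of order $\gamma$ obeys a closed equation. It is convenient to use the variables $z=x^\beta$ and $w=y^\beta$ and to put
\[
z\oplus w:=(x+y)^\beta,\qquad r(z,w):=K_0(x,y)\,y^{-\gamma}.
\]
Note that $z\vee w\leq z\oplus w\leq2^\beta(z\vee w)$. The next lemma is proved in Appendix \ref{s:appendix}.

\begin{lem}\label{l:r}
We have $c(x+y)^\gamma\leq K_0(x,y)\leq C(x+y)^\gamma$. Moreover,
\begin{enumerate}
\item $c\leq r(z,w)\leq C$ and $|r(z,w)-2|\leq Cz/w$ for $z\leq2w$,
\item $r(z,w)\log\frac{z\oplus w}{z}\leq Cw/z$ for $w\leq z$,
\item $z\,r(z,w)\big(\frac1z-\frac1{z\oplus w}\big)+w\,r(w,z)\big(\frac1w-\frac1{z\oplus w}\big)=2$ for all $z,w>0$.
\end{enumerate}
\end{lem}

Suppose that $\psi$ is constant on $(0,b]$ and that $|\psi(z')-\psi(z)|\leq1\wedge|\log(z'/z)|$ for all $z,z'$. Treating $z\leq w$ and $w\leq z$ separately, we obtain from statements (1) and (2) that
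\begin{equation}\label{e:basic}
|\psi(z\oplus w)-\psi(z)|\,\frac{r(z,w)}{w}\leq\frac Cb\,1_{\{z\vee w>2^{-\beta}b\}}.
\end{equation}
By a \emph{test function} we mean a function $\psi\in C^1((0,\infty))$ whose derivative has compact support in $(0,\infty)$. For a test function, the left-hand side of \eqref{e:basic} is bounded and continuous.

\begin{defn}
A \emph{weight} is a continuous symmetric function $\kappa:(0,\infty)^2\to[0,2]$ with $\kappa\geq1$ on $\{\rho\leq2\}$. For a weight $\kappa$ and a finite measure $\mu$ on $(0,\infty)$ let
\[
\A\psi(z):=-z\psi'(z)+\int\big(\psi(z\oplus w)-\psi(z)\big)\kappa(z,w)r(z,w)\,\nu(dw).
\]
We call $\mu$ \emph{$\kappa$-stationary} if $\int\A\psi\,d\mu=0$, that is,
\begin{equation}\label{e:stat}
\int z\psi'(z)\,\mu(dz)=\iint\big(\psi(z\oplus w)-\psi(z)\big)\kappa r\,\nu(dw)\mu(dz)
\end{equation}
for every test function $\psi$.
\end{defn}

The operator $\A$ generates the motion of a tagged unit of mass in self-similar variables. Weights need not be homogeneous.

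\begin{lem}\label{l:flux}
Let $\mu$ be $\kappa$-stationary.
\begin{enumerate}
\item We have $b\,\mu(db)=J(b)\,db$, where
\[
J(b):=\iint1_{\{z\leq b<z\oplus w\}}\kappa r\,\nu(dw)\mu(dz).
\]
\item Equation \eqref{e:stat} holds for every monotone locally Lipschitz function $\psi$, possibly with both sides infinite. It also holds for every Lipschitz function with compact support in $(0,\infty)$.
\item If $\mu\in\Prob$ and $\kappa(x^\beta,y^\beta)=K(x,y)/K_0(x,y)$ for a kernel $K$, then $\mu$ is the image of $x\Phi(x)\,dx$ under $x\mapsto x^\beta$ for a profile $\Phi$ of $K$.
\end{enumerate}
\end{lem}
\begin{proof}
For monotone locally Lipschitz $\psi$, Tonelli's theorem shows that the right-hand side of \eqref{e:stat} equals $\int\psi'(b)J(b)\,db$. Every nonnegative continuous function with compact support is the derivative of a test function. This proves (1) and then the first part of (2). The second part follows by taking differences.

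By (1), $\mu$ is the image of a measure of the form $x\Phi(x)\,dx$, and $J(x^\beta)=x^2\Phi(x)/\beta$ almost everywhere. Since $\kappa r/w=K(x,y)/y$ in the situation of (3), this identity is \eqref{e:profile}.
\end{proof}

For $\psi_b(z):=\log((z\vee b)\wedge2b)$ we get in particular
\begin{equation}\label{e:dyadic}
\mu((b,2b])=\iint\big(\psi_b(z\oplus w)-\psi_b(z)\big)\kappa r\,\nu(dw)\mu(dz).
\end{equation}
Keeping only the jumps which cross the whole interval yields
\begin{equation}\label{e:cross}
\mu((b,2b])\geq\log2\iint1_{\{z\leq b,\ w\geq2b\}}\,\kappa r\,\nu(dw)\mu(dz).
\end{equation}

\begin{rem}\label{r:scaling}
If $\mu$ is $\kappa$-stationary and $s>0$, then $\mu^s(E):=\mu(sE)/s$ is stationary for the weight $\kappa(s\,\cdot,s\,\cdot)$. We call this \emph{rescaling by $s$}. It replaces $m(b)$ by $m(sb)/s$ and $\nu(E)$ by $\nu(sE)$.
\end{rem}

In order to select a particular profile, we allow the weight to react to the solution.

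\begin{thm}[Existence]\label{t:existence}
Let $(\kappa_\mu)_{\mu\in\Prob}$ be weights such that $(\mu,z,w)\mapsto\kappa_\mu(z,w)$ is continuous. Then there is $\mu\in\Prob$ which is $\kappa_\mu$-stationary and satisfies
\begin{equation}\label{e:linear}
m(b)\leq C_0b,\qquad b>0,
\end{equation}
with a constant $C_0$ that depends only on $\gamma$.
\end{thm}

We prove this in Section \ref{s:proofexistence}. Observe that \eqref{e:linear} is invariant under rescaling and implies
\begin{equation}\label{e:nudyadic}
\nu((b,2b])\leq2C_0,\qquad b>0.
\end{equation}

\section{Counterexamples}\label{s:examples}
We call a profile \emph{rapidly decaying} if $\int x^k\Phi(x)\,dx<\infty$ for all $k\geq1$. Recall that $Q=xy/(x+y)^2$.

\begin{thm}[Non-uniqueness]\label{t:main}
For every $\gamma<1$ there is a smooth kernel $H$, vanishing for $x/y$ outside a compact subset of $(0,\infty)$, with the following properties.
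\begin{enumerate}
\item For every $n\in\mathbb N$ there is $\eps>0$ such that each kernel $K$ with
\[
H\leq K\leq H+\eps(x+y)^\gamma
\]
has at least $2^n$ rapidly decaying profiles.
\item For every $\alpha>0$ there is $\eps>0$ such that each kernel $K$ with
\[
H\leq K\leq H+\eps(x+y)^\gamma Q^\alpha
\]
has uncountably many rapidly decaying profiles.
\end{enumerate}
\end{thm}

The theorem is derived in Section \ref{s:ladders}. Its hypotheses leave enough room for very regular kernels.

\begin{ex}[Analytic kernels]\label{ex:analytic}
Let $\gamma<1$, $\alpha\geq0$ and $n\in\mathbb N$. There is a polynomial $P$, strictly positive on $[0,1/4]$, such that
\[
K(x,y)=(x+y)^\gamma Q^\alpha P(Q)
\]
has at least $2^n$ profiles if $\alpha=0$, and uncountably many if $\alpha>0$. For $\gamma=\alpha=0$ this is a rational function which is bounded above and away from zero.
\end{ex}
\begin{proof}
The function $H(x,y)(x+y)^{-\gamma}Q^{-\alpha}$ is symmetric and homogeneous of degree zero. Hence it equals $h(Q)$ for a continuous function $h\geq0$ on $[0,1/4]$ which vanishes near $0$. Take $\eps$ from Theorem \ref{t:main}. By Weierstrass' theorem there is a polynomial $P$ with $h<P<h+\eps$ on $[0,1/4]$.
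\end{proof}

The usual classification of kernels \cite{dongen.ernst.88} refers to their degree and to their behaviour as $x/y\to0$. These data do not suffice to guarantee uniqueness, even if they are those of a classical kernel.

\begin{ex}[Modified classical kernels]
Let $0<\gamma<1$. For all large $\lambda$, the kernel $(xy)^{\gamma/2}+\lambda H$ has uncountably many profiles. For $0\leq\gamma<1$, the number of profiles of $x^\gamma+y^\gamma+\lambda H$ tends to infinity with $\lambda$. These kernels agree with the product kernel and the sum kernel, respectively, outside a compact range of ratios.
\end{ex}
\begin{proof}
Divide by $\lambda$ and apply Theorem \ref{t:main} and Remark \ref{r:multiple}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Each profile yields a solution \eqref{e:ansatz} whose mass distribution $xf(t,x)\,dx$ tends to $\delta_0$ as $t\downarrow0$. Hence we obtain uncountably many solutions of \eqref{e:smol} which start from the origin, in analogy with \cite{kallsen.kruehner.16}.
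\item For $\gamma=0$, the kernel $H$ constructed below satisfies $0\leq H\leq2$, and $H=2$ for $1/R\leq x/y\leq R$ with $R$ as large as we please. So uniform closeness to the constant kernel, as assumed in \cite{canizo.throm.21}, cannot be weakened to locally uniform closeness.
\item Our kernels are designed for the purpose. We make no claim about particular physical kernels or about the dynamical stability of the profiles.
\end{enumerate}
\end{rem}

\section{Ladders and the uniqueness problem}\label{s:ladders}
The construction depends on one large parameter $R$. Put
\[
\delta:=0.001,\qquad\theta_1:=1.7,\qquad\theta_2:=1.8,\qquad a:=R^{-1}\log R,
\]
and, for $j=1,2$,
\[
B_j:=R^{\theta_j-2+\delta}\,\chi_{[R^{\theta_j-\delta},R^{\theta_j+\delta}]},\qquad
q_j^-:=R^{-\theta_j-0.05},\qquad q_j^+:=R^{-\theta_j}.
\]
We write $B:=B_1+B_2$. For large $R$ the functions $\chi(\cdot/R)$, $B_1$, $B_2$ have disjoint supports, and $B\leq R^{-0.199}$. With $\rho=\rho(x^\beta,y^\beta)$ we define
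\begin{equation}\label{e:H}
H(x,y):=K_0(x,y)\big(\chi(\rho/R)+B(\rho)\big).
\end{equation}
This kernel is smooth because the bracket is constant near the diagonal.

\begin{defn}
Let $\mu$ be a finite measure on $(0,\infty)$.
\begin{enumerate}
\item A number $s>0$ is a \emph{rung} of $\mu$ if
\[
s/2\leq m(R^\delta s)\leq2s\qquad\text{and}\qquad\nu\big((R^\delta s,2Rs]\big)\leq R^{-1/8}.
\]
\item Let $S_\mu(s):=\int\chi(z/(as))\,\mu(dz)$. The \emph{ladder} of $\mu\in\Prob$ is the sequence given by $s_0:=1$ and $s_{i+1}:=S_\mu(s_i)$, as long as it stays positive.
\end{enumerate}
\end{defn}

The ladder is determined by $\mu$. The next theorem shows that the kernel is far from determining it.

\begin{thm}[Prescribed ladder]\label{t:ladder}
There is $R_0$, depending only on $\gamma$, such that the following holds for $R\geq R_0$. Let $n\in\{1,2,\dots,\infty\}$ and $K=H+K_0\,\omega(\rho)$, where $\omega:[1,\infty)\to[0,\infty)$ is continuous and
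\begin{equation}\label{e:omega}
\sup\omega\leq R^{-2n-1}\quad\text{if }n<\infty,\qquad
\sum_{k\geq0}\ \sup_{[2^k,2^{k+1}]}\omega\leq R^{-2}\quad\text{if }n=\infty.
\end{equation}
Let $(\sigma_i)_{0\leq i<n}$ be any sequence in $\{1,2\}$. Then $K$ has a rapidly decaying profile $\Phi$ with the following property. If $\mu$ is the image of $x\Phi(x)\,dx$ under $x\mapsto x^\beta$ and $(s_i)$ is its ladder, then $s_i$ is a rung of $\mu$ and
\[
q_{\sigma_i}^-<\frac{s_{i+1}}{s_i}<q_{\sigma_i}^+
\]
for all $0\leq i<n$.
\end{thm}

Section \ref{s:proofladder} contains the proof.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $R\geq R_0$ and let $H$ be given by \eqref{e:H}. The function $(K-H)/K_0$ is of the form $\omega(\rho)$. Lemma \ref{l:r} and $Q\leq\rho^{-1/\beta}$ give $0\leq\omega\leq C\eps$ in case (1) and $0\leq\omega(\rho)\leq C\eps\rho^{-\alpha/\beta}$ in case (2). Thus \eqref{e:omega} holds for small $\eps$, with $n=\infty$ in case (2). The intervals $(q_1^-,q_1^+)$ and $(q_2^-,q_2^+)$ are disjoint. Hence different sequences $(\sigma_i)$ give different ladders and therefore different profiles.
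\end{proof}

The following informal picture may guide the reader. Near the rung $1$, the measure $\mu$ resembles a profile of $K_0$. Mass which falls behind is recaptured at rate $2$ until it has drifted to $z\approx1/R$, where $\chi(\rho/R)$ switches off. So a flux of about $R^{-2}$ escapes. The escaped mass $q$ coagulates on its own and forms a dilated copy of the profile near $z=q$. In a stationary state, this copy must return exactly the flux it receives. If $q\approx q_j^+$, the bump $B_j$ returns about $R^{-2+\delta}$, which is too much. If $q\approx q_j^-$, at most $R^{-2.04}$ is returned, which is too little. There is a balance in both intervals, and the same choice arises again below the copy.

\begin{rem}
For kernels as in Example \ref{ex:analytic} with $\alpha>0$, formal arguments suggest $\Phi(x)\sim\mathrm{const}\cdot x^{-1-\gamma}$ as $x\to0$, cf.\ \cite{dongen.ernst.88}. This would imply convergence of $m(b)/b$ as $b\to0$. For large $R$ it fails for the profiles in Theorem \ref{t:ladder} with $n=\infty$. Indeed, $m(b)/b\geq R^{-\delta}/2$ at $b=R^\delta s_i$, whereas $m(b)/b\leq R^{-1}+R^{-1/8}$ at $b=2Rs_i$.
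\end{rem}

\section{Proofs}\label{s:proofs}
\subsection{Proof of the existence theorem}\label{s:proofexistence}
We approximate $\A$ by bounded generators on compact intervals.

\begin{proof}[Proof of Theorem \ref{t:existence}]
\emph{Step 1:}
For an integer $N\geq2$ let $I_N:=[1/N,N]$ and $z^-:=(ze^{-1/N})\vee(1/N)$. For a probability measure $\mu$ on $I_N$ and $\psi\in C(I_N)$ define
\[
\A^N_\mu\psi(z):=N\big(\psi(z^-)-\psi(z)\big)+\int\big(\psi((z\oplus w)\wedge N)-\psi(z)\big)\kappa_\mu r\,\nu(dw).
\]
The total jump rate is bounded by some number $L_N$, uniformly in $z$ and $\mu$. Hence
\[
\int\psi\,d(T\mu):=\int\big(\psi+L_N^{-1}\A_\mu^N\psi\big)\,d\mu
\]
defines a map $T$ of the probability measures on $I_N$ into themselves. It is weakly continuous. The Schauder--Tychonoff theorem provides a fixed point $\mu_N$, and
\begin{equation}\label{e:approx}
\int\A^N_{\mu_N}\psi\,d\mu_N=0,\qquad\psi\in C(I_N).
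\end{equation}

\emph{Step 2:}
Take $\psi(z)=z$. We have $N(z-z^-)\geq z/2-2/N$, and Lemma \ref{l:r}(1,2) gives $(z\oplus w-z)r\leq Cw$. So \eqref{e:approx} implies $\int z\,d\mu_N\leq C$.

\emph{Step 3:}
Fix $b>0$ and put
\[
g(z):=(b/z)^{1/2}\wedge(b/z)^2,\qquad G:=\int g\,d\mu_N.
\]
Then $N(g(z^-)-g(z))\leq Cg(z)$, and $g(\lambda z)\leq\lambda^{-1/2}g(z)$ for $\lambda\geq1$. Let $D_k:=(2^k,2^{k+1}]$, and let $\mathcal K$ be the set of $k\in\mathbb Z$ with $2^{k+1+\beta}\leq N$. For $z,w\in D_k$ and $k\in\mathcal K$ we have $(1\oplus\frac12)z\leq z\oplus w\leq N$ and therefore
\[
\big(g(z)-g(z\oplus w)\big)\frac{\kappa_{\mu_N}r}{w}\geq c\,2^{-k}g(2^k).
\]
All other upward jumps do not increase $g$. Thus \eqref{e:approx} yields
\[
\sum_{k\in\mathcal K}2^{-k}g(2^k)\mu_N(D_k)^2\leq CG.
\]
On $D_k$ with $k\notin\mathcal K$ we have $g(z)\leq b/z\leq Cb$. Since $\sum_{k\in\mathbb Z}2^kg(2^k)\leq Cb$, the Cauchy--Schwarz inequality gives
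\[
G\leq Cb+\sum_{k\in\mathcal K}g(2^k)\mu_N(D_k)\leq Cb+C\sqrt{bG}.
\]
Hence $\mu_N((0,b])\leq G\leq C_0b$.

\emph{Step 4:}
By Steps 2 and 3, a subsequence of $(\mu_N)$ converges to some $\mu\in\Prob$ which satisfies \eqref{e:linear}. Let $\psi$ be a test function. For large $N$ the truncations at $1/N$ and $N$ do not affect $\A^N_{\mu_N}\psi$. The first term of $\A^N_{\mu_N}\psi$ tends to $-z\psi'(z)$ uniformly. The function $(\psi(z\oplus w)-\psi(z))r/w$ is bounded and continuous, and $\kappa_{\mu_N}\to\kappa_\mu$ boundedly and locally uniformly. By tightness we can pass to the limit in \eqref{e:approx} and obtain \eqref{e:stat}.
\end{proof}

\subsection{Proof of the ladder theorem}\label{s:proofladder}
We first show that a nearly isolated portion of mass concentrates at its own scale, cf.\ Lemma \ref{l:concentration}. Then we describe the neighbourhood of a rung as $R\to\infty$ and locate the next rung, cf.\ Lemmas \ref{l:shape} and \ref{l:next}. Lemmas \ref{l:heavy} and \ref{l:light} contain the two flux imbalances. Finally, we choose a feedback which enforces the prescribed ladder and deduce from these lemmas that it is inactive.

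\begin{lem}[Concentration]\label{l:concentration}
Let $\mu$ be $\kappa$-stationary for some weight $\kappa$. For $0<b\leq A$ and $k\in\mathbb N$ we have
\[
\mu((b,2A])\leq C_k\Big(\mu((A,2A])\log\frac{4A}b+\frac{m(2A)^{k+1}}{b^k}\Big).
\]
If $\mu\in\Prob$, then $\mu((b,\infty))\leq C_kb^{-k}$.
\end{lem}
\begin{proof}
Write $F:=\mu((A,2A])$, $M:=m(2A)$, $\tau(b):=\mu((b,2A])$ and $L:=2^{\lceil\beta\rceil}$. Let $b\leq A/2$ and consider \eqref{e:dyadic}. Only points $z\leq2b\leq A$ contribute. By \eqref{e:cross} at level $A$, the pairs with $w>2A$ contribute at most $F$. Applying \eqref{e:basic} to the other pairs gives
\[
\mu((b,2b])\leq F+C\frac Mb\,\tau(b/L).
\]
For $b=2^{-i}A$ with an integer $i\geq0$, summation over dyadic intervals yields
\[
\tau(b)\leq(i+1)F+C\frac Mb\,\tau(b/L).
\]
If $b\geq M$, we iterate this inequality $k$ times and use $\tau\leq M$ to obtain the claim. If $b<M$, the claim follows directly from $\tau\leq M$. A general $b$ is rounded down to the form $2^{-i}A$.

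For the last statement, let $A=2^i\to\infty$ along a sequence with $i\,\mu((2^i,2^{i+1}])\to0$. Such a sequence exists because $\mu$ is finite.
\end{proof}

The remaining lemmas are asymptotic, and it is convenient to state them for sequences.

\begin{defn}
A \emph{standard sequence} is a sequence of triples $(R,\kappa,\mu)$ with $R\to\infty$ such that, for each member,
\begin{enumerate}
\item $\kappa$ is a weight with $1\leq\kappa\leq1+1/R$ on $\{\rho\leq R\}$,
\item $\mu$ is $\kappa$-stationary and satisfies \eqref{e:linear},
\item $1$ is a rung of $\mu$.
\end{enumerate}
We put $q:=S_\mu(1)$, so that $m(a)\leq q\leq m(2a)$.
\end{defn}

The index of the sequence is suppressed, and we discard finitely many members without mention. From now on, constants may depend on the sequence but not on its index. Terms $o(1)$ tend to zero along the sequence. If $s$ is a rung of $\mu$ for each member, where $s$ may vary, then rescaling by $s$ produces another standard sequence.

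\begin{lem}[Shape of a rung]\label{l:shape}
Every standard sequence has a subsequence with the following properties.
\begin{enumerate}
\item The restrictions of $\mu$ to $(0,2R^\delta]$ converge weakly to a finite measure $\mu_\infty$ of mass at least $1/2$. The measure $\nu_\infty(dz):=z^{-1}\mu_\infty(dz)$ has mass $1$, and $\mu_\infty((0,b))>0$ for all $b>0$.
\item $\limsup\nu((b,2R])\leq1$ for every fixed $b>0$.
\item Uniformly in $b\in[a,1]$ we have
\[
\mu((a,b])\leq b^2R^{o(1)},\qquad\nu((a,b])\leq bR^{o(1)},\qquad\nu((a,b])\leq Cb^{1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1:}
Since $1$ is a rung, $F:=\mu((R^\delta,2R^\delta])\leq2R^{\delta-1/8}$. So the restrictions have mass in $[1/2,3]$. They are tight by \eqref{e:linear} and by Lemma \ref{l:concentration} with $A=R^\delta$. Let $\mu_\infty$ be the limit along a subsequence.

Fix a test function $\psi$. For large $R$, only points $z\leq R^\delta$ contribute to \eqref{e:stat}. By \eqref{e:cross}, the contribution of the pairs with $w>2R^\delta$ is $O(F)$. As $\kappa\to1$ boundedly and locally uniformly, we can pass to the limit in the remaining part. Hence $\mu_\infty$ is stationary for the weight $1$.

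\emph{Step 2:}
Apply \eqref{e:stat} to $\mu_\infty$ and $\psi(z)=-1/(z\vee b)$. Keeping only the pairs with $z,w>b$ and symmetrising with Lemma \ref{l:r}(3), we get
\[
\nu_\infty((b,\infty))\geq\nu_\infty((b,\infty))^2.
\]
Both sides are finite. Therefore the total mass $N$ of $\nu_\infty$ lies in $(0,1]$. The function $\psi(z)=-1/z$ now gives $N=N^2$, so $N=1$.

Suppose that $z_0:=\inf\operatorname{supp}\mu_\infty>0$. Then $r(z,w)\leq C$ for $z\leq2z_0$ and $w\geq z_0$. By Lemma \ref{l:flux}(1),
\[
\mu_\infty((0,z_0e^t])=\int_{z_0}^{z_0e^t}J(b)\,\frac{db}b\leq Ct\,\mu_\infty((0,z_0e^t])
\]
for $0<t\leq\log2$. This is impossible for small $t$, and (1) follows.

For fixed $A>b$ we have $\limsup\nu([b,A])\leq1$ by (1). Moreover, $\nu((A,2R])\leq2/A+R^{-1/8}$ because $1$ is a rung. Letting $A\to\infty$ proves (2).

\emph{Step 3:}
Fix $1<p<p'<2$. By (1) and Lemma \ref{l:r}(1), there are constants $A'>A>1$ such that
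\[
\int_{(1/A,A)}r(z,w)\,\nu(dw)\geq p',\qquad z\leq1/A',
\]
for large $R$. If $a<z\leq1/A'$ and $1/A<w<A$, then $\rho\leq A/a\leq R$ and hence $\kappa\geq1$. Apply \eqref{e:stat} to the nonincreasing function $\psi(z):=((z\vee a)^{-p}-A^p)\vee0$, which vanishes on $[1/A,\infty)$. We obtain
\[
p\int_{(a,1/A]}z^{-p}\,d\mu\geq p'\int_{(a,1/A']}(z^{-p}-A^p)\,d\mu.
\]
Since $m(1)\leq2$ and $p'>p$, it follows that $\int_{(a,1]}z^{-p}\,d\mu\leq C_p$. Consequently, $\mu((a,b])\leq C_pb^p$ and $\nu((a,b])\leq C_pb^{p-1}$. The choice $p=3/2$ gives the last bound in (3). The other two follow because $b\geq1/R$ and $p<2$ is arbitrary.
\end{proof}

\begin{lem}[The next rung]\label{l:next}
Along a subsequence as in Lemma \ref{l:shape} we have
\begin{equation}\label{e:leak}
\mu((a,2a])\leq R^{-2+o(1)}.
\end{equation}
If $q_2^-/2\leq q\leq2q_1^+$ for all members, then $q$ is a rung of $\mu$ for large $R$.
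\end{lem}
\begin{proof}
Inequality \eqref{e:leak} is Lemma \ref{l:shape}(3) with $b=2a$. Now let $R^{-1.85}/2\leq q\leq2R^{-1.7}$. Then $m(2a)/q\to1$. Lemma \ref{l:concentration} with $A=a$ and $k=1/\delta$ yields
\[
\mu((R^\delta q,2a])\leq R^{-2+o(1)}+Cq/R\leq R^{-2+o(1)}.
\]
Hence $m(R^\delta q)/q\to1$. Using Lemma \ref{l:shape}(3) once more, we get
\[
\nu((R^\delta q,2Rq])\leq\frac{R^{-2+o(1)}}q+\nu((a,2Rq])\leq R^{-0.15+o(1)}+R^{-0.7+o(1)},
\]
which is eventually smaller than $R^{-1/8}$.
\end{proof}

In the next two lemmas, $j\in\{1,2\}$ is fixed and
\[
Z:=\{(z,w):z\leq w,\ R^{-1/4}\leq w\leq R^{1/4}\}.
\]

\begin{lem}[Flux imbalance I]\label{l:heavy}
There is no standard sequence each of whose members satisfies one of the following conditions:
\begin{enumerate}
\item $q\geq2q_j^+$ and $\kappa\geq1$ on $Z$,
\item $q_j^+\leq q\leq2q_j^+$ and $\kappa\geq B_j(\rho)$ on $Z$.
\end{enumerate}
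\end{lem}
\begin{proof}
Otherwise, pass to a subsequence as in Lemma \ref{l:shape} on which the same condition holds throughout. Choose $A$ such that $\nu((1/A,A))\geq1/2$ for large $R$.

In case (1), inequality \eqref{e:cross} gives $\mu((a,2a])\geq c\,m(a)$. Thus $q\leq m(2a)\leq C\mu((a,2a])$, which contradicts \eqref{e:leak}.

In case (2), $q$ is a rung by Lemma \ref{l:next}. Apply Lemma \ref{l:shape}(1) to the sequence rescaled by $q$. After passing to a further subsequence and enlarging $A$, we have $\mu((q/A,Aq))\geq q/4$. For $z\in(q/A,Aq)$ and $w\in(1/A,A)$, the ratio $w/z$ lies within a constant factor of $R^{\theta_j}$. So $\kappa(z,w)\geq R^{\theta_j-2+\delta}$ for large $R$. Now \eqref{e:cross} yields
\[
\mu((a,2a])\geq c\,qR^{\theta_j-2+\delta}\geq cR^{-2+\delta},
\]
again in contradiction to \eqref{e:leak}.
\end{proof}

\begin{lem}[Flux imbalance II]\label{l:light}
Put $a_*:=R^{-1.2}$. There is no standard sequence each of whose members satisfies all of the following conditions, with some continuous function $\omega\geq0$ that may depend on the member:
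\begin{enumerate}
\item $q\leq q_j^-$,
\item $\int_{(z\vee a_*,\infty)}\omega(w/z)\,\nu(dw)\leq1/R$ for all $z>0$,
\item $\kappa\leq\chi(\rho/R)+B(\rho)+\omega(\rho)$ for $w>z\vee a_*$,
\item if $q\leq q_j^-/2$, then $\kappa\leq\chi(\rho/R)+\omega(\rho)$ on $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Otherwise, pass to a subsequence as in Lemma \ref{l:shape} on which either $q\leq q_j^-/2$ throughout or $q>q_j^-/2$ throughout. Note that $2a_*<a$ and $m(a)\leq q\leq R^{-1.75}$. We derive incompatible bounds for $\mu((a_*,2a_*])$.

\emph{Step 1:}
We estimate the rate at which mass is recaptured. By Lemma \ref{l:shape}(3),
\begin{equation}\label{e:sparse}
\frac{m(a_*)}{a_*}+\nu((a_*,b])\leq\frac{m(a)}{a_*}+\nu((a,b])\leq R^{-0.55}+Cb^{1/2}
\end{equation}
for $b\in[a,1]$. The left-hand side dominates $m(z)/z$ for $a_*<z\leq b$. For $z>a_*$ define
\[
\Lambda(z):=\int\Big(1\wedge3\log\frac{z\oplus w}z\Big)\kappa r\,\nu(dw).
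\]
By Lemma \ref{l:r}(2), the points $w\leq z$ contribute at most $Cm(z)/z$. For $w>z$ we use condition (3). The term $B$ contributes at most $CR^{-0.199}\log R$ by \eqref{e:nudyadic}, and $\omega$ contributes at most $C/R$ by condition (2). Hence
\[
\Lambda(z)\leq C\frac{m(z)}z+\int_{(z,2Rz]}r(z,w)\,\nu(dw)+o(1)
\]
uniformly in $z>a_*$.

For $z\leq R^{-1-\delta}$, inequality \eqref{e:sparse} with $b=2R^{-\delta}$ shows that $\Lambda(z)=o(1)$ uniformly. Next fix $b\in(0,1)$, let $z\leq b$, and split the integral at $w=b^{1/2}$. For the lower part we use \eqref{e:sparse}. On the upper part we have $r\leq2+Cb^{1/2}$, and Lemma \ref{l:shape}(2) applies. This gives $\Lambda(z)\leq2+Cb^{1/4}+o(1)$ with $C$ independent of $b$. Put
\[
p(z):=\begin{cases}\delta&\text{for }z\leq R^{-1-\delta},\\2+\delta&\text{for }z>R^{-1-\delta}.\end{cases}
\]
We conclude that there is a fixed $b\in(0,1)$ such that, for large $R$,
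\begin{equation}\label{e:rate}
\Lambda(z)\leq p(z)-\delta/2,\qquad a_*<z\leq b.
\end{equation}

\emph{Step 2:}
We bound the escaping flux from below. For $z\geq2a_*$ let
\[
h(z):=\exp\Big(-\int_{2a_*}^zp(v)\,\frac{dv}v\Big).
\]
Then $h(b)\geq h(1)\geq R^{-0.2\delta-(2+\delta)(1+\delta)}\geq R^{-2.004}$. Define
\[
\psi(z):=\begin{cases}
0&\text{for }z\leq a_*,\\
(1-h(b))\log_2(z/a_*)&\text{for }a_*<z\leq2a_*,\\
(h(z)-h(b))\vee0&\text{for }z>2a_*.
\end{cases}
\]
This function has values in $[0,1]$ and compact support, and it is $3$-Lipschitz as a function of $\log z$. We have $\A\psi\geq0$ on $(0,a_*)$ and $\A\psi=0$ on $(b,\infty)$. On $(a_*,2a_*)$ we have $\A\psi\geq-3-\Lambda\geq-4$. For $2a_*<z<b$ we use
\[
\psi(z)-\psi(z\oplus w)\leq h(z)-h(z\oplus w)\leq h(z)\Big(1\wedge3\log\frac{z\oplus w}z\Big).
\]
Together with \eqref{e:rate}, this gives $\A\psi\geq h\,(p-\Lambda)\geq\delta h(b)/2$ almost everywhere on $(2a_*,b)$. Since $\int\A\psi\,d\mu=0$ by Lemma \ref{l:flux}, we obtain
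\[
4\mu((a_*,2a_*])\geq\tfrac\delta2\,h(b)\,\mu((2a_*,b)).
\]
The last factor is bounded away from zero by Lemma \ref{l:shape}(1) and \eqref{e:linear}. Thus
\begin{equation}\label{e:lower}
\mu((a_*,2a_*])\geq cR^{-2.004}.
\end{equation}

\emph{Step 3:}
We bound the returning flux from above, using \eqref{e:dyadic} at level $a_*$. By \eqref{e:basic}, the pairs with $w\leq a$ contribute at most $Cm(a)^2/a_*\leq CR^{-2.3}$. Therefore
\begin{equation}\label{e:return}
\mu((a_*,2a_*])\leq CR^{-2.3}+C\iint1_{\{z\leq2a_*,\ w>a\}}\,\kappa\,\nu(dw)\mu(dz).
\end{equation}
We insert the bounds (3) and (4) for $\kappa$. The term $\omega$ contributes at most $q/R\leq R^{-2.75}$ to the double integral.

The term $\chi(\rho/R)$ requires $w\leq2Rz$, and $\nu((a,2Rz])\leq zR^{1+o(1)}$ by Lemma \ref{l:shape}(3). So the points $z\leq R^{-1.6}$ contribute at most $qR^{-0.6+o(1)}\leq R^{-2.35+o(1)}$. By \eqref{e:leak} we have $m(2a)\leq2R^{-1.75}$, and Lemma \ref{l:concentration} with $k=2$ gives
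\[
\mu((R^{-1.6},2a])\leq R^{-2+o(1)}+CR^{-5.25+3.2}\leq R^{-2+o(1)}.
\]
Hence the points $z\in(R^{-1.6},2a_*]$ contribute at most $R^{-2.2+o(1)}$.

\emph{Step 4:}
It remains to treat the term $B$. It requires $w\leq4R^{1.8+\delta}a_*\leq2R$. By Lemma \ref{l:shape}(3), and since $1$ is a rung,
\[
\nu\big((a,R^{-1/4})\cup(R^\delta,2R]\big)\leq2R^{-1/8}.
\]
These values of $w$ contribute at most $2R^{-1/8}R^{-0.199}q\leq2R^{-2.074}$.

Now let $w\in[R^{-1/4},R^\delta]$. This interval has $\nu$-measure at most $C\log R$. If $q\leq q_j^-/2$, the term $B$ is absent here by condition (4). So assume that $q_j^-/2<q\leq q_j^-$. A bump $B_{j'}$ with $j'\leq j$ contributes at most
\[
CR^{\theta_{j'}-2+\delta}q\log R\leq R^{-2.049+o(1)}.
\]
The only other case is $j=1$ and $j'=2$. Then $B_2(w/z)>0$ forces
\[
z\leq2R^{-1.8+2\delta}\leq4R^{-0.048}q.
\]
By Lemma \ref{l:next}, $q$ is a rung. We apply \eqref{e:linear} and Lemma \ref{l:shape}(3) to the sequence rescaled by $q$. Along a further subsequence this gives
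\[
m(4R^{-0.048}q)\leq q\big(C_0a+R^{-0.096+o(1)}\big)\leq R^{-1.846+o(1)}.
\]
Thus $B_2$ contributes at most $R^{-0.199-1.846+o(1)}=R^{-2.045+o(1)}$.

Altogether, \eqref{e:return} yields $\mu((a_*,2a_*])\leq R^{-2.04}$ for large $R$, which contradicts \eqref{e:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ladder}]
\emph{Step 1:}
We define the feedback. Let $R$ be large and let $n,\omega,(\sigma_i)$ be as in the theorem. For $\mu\in\Prob$ put $\bar s_0:=1$ and, for $0\leq i<n$,
\begin{align*}
p_i&:=S_\mu(\bar s_i)/\bar s_i,&\bar s_{i+1}&:=\bar s_i\big((p_i\vee q_{\sigma_i}^-)\wedge q_{\sigma_i}^+\big),\\
\lambda_i^+&:=1-\chi(p_i/q_{\sigma_i}^+),&\lambda_i^-&:=\chi(2p_i/q_{\sigma_i}^-).
\end{align*}
By induction, these numbers depend continuously on $\mu$. We have $\lambda_i^+=0$ if $p_i\leq q_{\sigma_i}^+$, and $\lambda_i^+=1$ if $p_i\geq2q_{\sigma_i}^+$. Similarly, $\lambda_i^-=0$ if $p_i\geq q_{\sigma_i}^-$, and $\lambda_i^-=1$ if $p_i\leq q_{\sigma_i}^-/2$. With $\zeta:=\chi_{[R^{-1/4},R^{1/4}]}$ let
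\begin{align*}
\kappa_\mu(z,w):={}&\chi(\rho/R)+B(\rho)+\omega(\rho)\\
&+\sum_{0\leq i<n}\zeta\Big(\frac{z\vee w}{\bar s_i}\Big)\Big(\lambda_i^+\big(1-\chi(\rho/R)\big)-\lambda_i^-B(\rho)\Big).
\end{align*}
Since $\bar s_{i+1}\leq R^{-1.7}\bar s_i$, the summands have disjoint supports, and the sum is locally finite uniformly in $\mu$. So $\kappa_\mu(z,w)$ is jointly continuous. As $\omega\leq R^{-2}$, we have $0\leq\kappa_\mu\leq2$, and $1\leq\kappa_\mu\leq1+1/R$ on $\{\rho\leq R\}$.

Theorem \ref{t:existence} provides a $\kappa_\mu$-stationary $\mu\in\Prob$ with \eqref{e:linear}. By Lemma \ref{l:concentration}, $\mu$ has finite moments of all positive orders and $\mu((R^\delta,\infty))\leq C/R$, where $C$ depends only on $\gamma$. In particular, $\bar s_0=1$ is a rung if $R$ is large.

\emph{Step 2:}
Call an index $i<n$ \emph{good} if $q_{\sigma_i}^-<p_i<q_{\sigma_i}^+$ and $\bar s_{i+1}$ is a rung of $\mu$. Suppose that all indices are good. Then all $\lambda_i^\pm$ vanish, so that $\kappa_\mu(x^\beta,y^\beta)=K(x,y)/K_0(x,y)$. Moreover, $(\bar s_i)$ is the ladder of $\mu$. Lemma \ref{l:flux}(3) then yields a profile with all the required properties.

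\emph{Step 3:}
Suppose that no $R_0$ as in the theorem exists. Then there is a sequence of data $(R,n,\omega,\sigma)$ with $R\to\infty$ such that the measure $\mu$ from Step 1 has an index which is not good. Let $i$ be the first such index; it may vary along the sequence. Then $\bar s_i$ is a rung and $\lambda_k^\pm=0$ for $k<i$. Rescaling by $\bar s_i$ gives a standard sequence with $q=p_i$.

After rescaling, the summands of index $k>i$ in the weight are supported in $\{z\vee w\leq2R^{-1.45}\}$. So they vanish for $w>a_*$, and in particular on $Z$. The factor $\zeta$ in the summand of index $i$ equals $1$ on $Z$. We pass to a subsequence as in Lemma \ref{l:shape} on which $\sigma_i=j$ is constant and one of the following three cases occurs throughout.

If $q_j^-<q<q_j^+$, Lemma \ref{l:next} shows that $\bar s_{i+1}=q\bar s_i$ is a rung of the original measure for large $R$. Then $i$ is good, a contradiction.

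If $q\geq q_j^+$, then $\lambda_i^-=0$. Moreover, $\lambda_i^+=1$ whenever $q\geq2q_j^+$. This contradicts Lemma \ref{l:heavy}.

If $q\leq q_j^-$, then $\lambda_i^+=0$. Moreover, $\lambda_i^-=1$ whenever $q\leq q_j^-/2$. So conditions (1), (3) and (4) of Lemma \ref{l:light} hold. We check condition (2) in the original variables, where the integral extends over $w>z\vee a_*\bar s_i$. For $n=\infty$ it is at most $2C_0R^{-2}\leq1/R$ by \eqref{e:omega} and \eqref{e:nudyadic}. For $n<\infty$ we have $a_*\bar s_i\geq R^{-1.2-1.85(n-1)}\geq R^{-2n}$. Since $\nu((R^{-2n},\infty))\leq R^{2n}$ for $\mu\in\Prob$, the integral is again at most $1/R$ by \eqref{e:omega}. This contradicts Lemma \ref{l:light} and completes the proof.
\end{proof}

\appendix
\section{The reference kernel}\label{s:appendix}
\begin{proof}[Proof of Lemma \ref{l:r}]
The denominator of $K_0$ can be written as
\begin{equation}\label{e:D}
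D:=x^\gamma+y^\gamma-(x+y)^\gamma=x\Big(\frac1z-\frac1{z\oplus w}\Big)+y\Big(\frac1w-\frac1{z\oplus w}\Big).
\end{equation}
Both summands are positive. We have $r(z,w)=2x^\gamma/D$, hence $z\,r(z,w)=2x/D$ and $w\,r(w,z)=2y/D$. So statement (3) is a reformulation of \eqref{e:D}.

Let $x\leq y$. The first summand in \eqref{e:D} gives $D\geq(1-2^{-\beta})x^\gamma$. By the mean value theorem,
\[
|D-x^\gamma|=|(x+y)^\gamma-y^\gamma|\leq|\gamma|\,xy^{-\beta}=|\gamma|\,x^\gamma z/w.
\]
This proves (1) for $z\leq w$. It extends to $z\leq2w$ because $r$ is a positive continuous function of $z/w$. It also shows that $K_0=ry^\gamma$ is comparable to $(x+y)^\gamma$ for $x\leq y$, and hence for all $x,y$ by symmetry.

Finally, let $y\leq x$. Then $r=K_0y^{-\gamma}\leq C(x/y)^\gamma$ and $\log((z\oplus w)/z)\leq\beta y/x$. The product is at most $C(y/x)^\beta=Cw/z$, which is (2).
\end{proof}

\begin{thebibliography}{99}

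\bibitem{canizo.throm.21}
J.~A. Ca\~nizo and S.~Throm, \emph{The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel}, J. Differential Equations \textbf{270} (2021).

\bibitem{deaconu.al.02}
M.~Deaconu, N.~Fournier, and E.~Tanr\'e, \emph{A pure jump Markov process associated with Smoluchowski's coagulation equation}, Ann. Probab. \textbf{30} (2002).

\bibitem{delpino.felmer.96}
M.~del Pino and P.~Felmer, \emph{Local mountain passes for semilinear elliptic problems in unbounded domains}, Calc. Var. Partial Differential Equations \textbf{4} (1996).

\bibitem{dongen.ernst.88}
P.~G.~J. van Dongen and M.~H. Ernst, \emph{Scaling solutions of Smoluchowski's coagulation equation}, J. Stat. Phys. \textbf{50} (1988).

\bibitem{escobedo.al.05}
M.~Escobedo, S.~Mischler, and M.~Rodriguez Ricard, \emph{On self-similarity and stationary problem for fragmentation and coagulation models}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{22} (2005).

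\bibitem{ferreira.al.24}
M.~A. Ferreira, J.~Lukkarinen, A.~Nota, and J.~J.~L. Vel\'azquez, \emph{Non-power law constant flux solutions for the Smoluchowski coagulation equation}, SIAM J. Math. Anal. \textbf{56} (2024).

\bibitem{fournier.laurencot.05}
N.~Fournier and Ph.~Lauren\c{c}ot, \emph{Existence of self-similar solutions to Smoluchowski's coagulation equation}, Comm. Math. Phys. \textbf{256} (2005).

\bibitem{herrmann.al.17}
M.~Herrmann, B.~Niethammer, and J.~J.~L. Vel\'azquez, \emph{Instabilities and oscillations in coagulation equations with kernels of homogeneity one}, Quart. Appl. Math. \textbf{75} (2017).

\bibitem{kallsen.kruehner.16}
J.~Kallsen and P.~Kr\"uhner, \emph{On uniqueness of solutions to martingale problems --- counterexamples and sufficient criteria}, arXiv:1607.02998 (2016).

\bibitem{laurencot.18}
Ph.~Lauren\c{c}ot, \emph{Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels}, J. Stat. Phys. \textbf{171} (2018).

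\bibitem{laurencot.al.18}
Ph.~Lauren\c{c}ot, B.~Niethammer, and J.~J.~L. Vel\'azquez, \emph{Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel}, Kinet. Relat. Models \textbf{11} (2018).

\bibitem{leyvraz.03}
F.~Leyvraz, \emph{Scaling theory and exactly solved models in the kinetics of irreversible aggregation}, Phys. Rep. \textbf{383} (2003).

\bibitem{mcleod.al.11}
J.~B. McLeod, B.~Niethammer, and J.~J.~L. Vel\'azquez, \emph{Asymptotics of self-similar solutions to coagulation equations with product kernel}, J. Stat. Phys. \textbf{144} (2011).

\bibitem{menon.pego.04}
G.~Menon and R.~L. Pego, \emph{Approach to self-similarity in Smoluchowski's coagulation equations}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{niethammer.al.16}
B.~Niethammer, S.~Throm, and J.~J.~L. Vel\'azquez, \emph{A uniqueness result for self-similar profiles to Smoluchowski's coagulation equation revisited}, J. Stat. Phys. \textbf{164} (2016).

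\bibitem{norris.99}
J.~R. Norris, \emph{Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent}, Ann. Appl. Probab. \textbf{9} (1999).

\bibitem{throm.21}
S.~Throm, \emph{Stability and uniqueness of self-similar profiles in $L^1$ spaces for perturbations of the constant kernel in Smoluchowski's coagulation equation}, Comm. Math. Phys. \textbf{383} (2021).

\end{thebibliography}

\end{document}
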